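\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Sym}{\mathrm{Sym}}

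\title[Genus one integrality in every dimension]{Genus one Gopakumar--Vafa integrality in every dimension, Chern characters, and Kawasaki--Riemann--Roch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a projective Calabi--Yau manifold of any dimension $n\geq3$, we put the genus one Gromov--Witten potential in Gopakumar--Vafa form with integer coefficients. The correction for rational curves is a universal expression in genus zero invariants with Chern character insertions, and the remaining integers count elliptic curves in ideal geometry. Klemm--Pandharipande and Pandharipande--Zinger proposed such transformations in dimensions $4$ and $5$ and asked for one in higher dimensions.

In particular, the exponential of $24$ times the genus one potential has integer coefficients in every dimension, and the constant $24$ is optimal. We also show that the Chern number which gives the correction in dimensions at most $5$ does not give it in dimension $6$.
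\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and context}
Let $X$ be a Calabi--Yau $n$-fold, i.e., a smooth complex projective variety of dimension $n\geq3$ with trivial canonical bundle. Let $\Lambda\subset H_2(X;\Z)$ be the monoid generated by the classes of curves. The letters $\beta,\gamma,\delta$ denote non-zero elements of $\Lambda$. We write $\gamma\leq\beta$ if $\beta-\gamma\in\Lambda$; for fixed $\beta$ there are finitely many such $\gamma$.

The space of stable maps $\Mbar_g(X,\beta)$ has virtual dimension $(n-3)(1-g)$, so for $n\geq4$ only genus $0$ and genus $1$ contribute to Gromov--Witten theory. In genus $0$, the Aspinwall--Morrison formula produces integers in every dimension, by a theorem of Ionel--Parker \cite{IP}. This leaves the rational numbers
\[
N_{1,\beta}=\deg\,[\Mbar_1(X,\beta)]^\vir,\qquad F_1=\sum_\beta N_{1,\beta}q^\beta.
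\]
Gopakumar--Vafa \cite{GV} for $n=3$, Klemm--Pandharipande \cite{KP} for $n=4$, and Pandharipande--Zinger \cite{PZ} for $n=5$ predicted that the equation
\begin{equation}\label{eq:GV}
F_1=\sum_\beta n_{1,\beta}\sum_{d\geq1}\frac{\sigma(d)}{d}q^{d\beta}-\frac1{24}\sum_\beta e_\beta\log(1-q^\beta),\qquad\sigma(d)=\sum_{i\mid d}i,
\end{equation}
defines integers $n_{1,\beta}$. In each case $e_\beta$ is an expression in genus $0$ invariants, chosen so that $n_{1,\beta}$ counts elliptic curves when $X$ is ``ideal''. For such $X$, the rational curves of class $\beta$ form a smooth compact family $\cM_\beta$, and
\begin{equation}\label{eq:PZ}
e_\beta=\int_{\cM_\beta}\big(2c_{n-3}-c_1c_{n-4}\big),\qquad n=3,4,5.
\end{equation}
The prediction for $n=3$ is proved in \cite{IP}. For $n=4$, Karpov--Thimm \cite{KT} have recently related these invariants to stable pairs.

Klemm--Pandharipande speculate that an integral transformation exists in every dimension, and they pose the problem of finding it \cite[Sections 0.2 and 0.6]{KP}. Pandharipande--Zinger expect contributions of the same form as above for $n\geq6$ and ask for a new method there, since their recursion already involves thirteen types of invariants for $n=5$ \cite[Section 0.5]{PZ}. Zinger's reduced invariants \cite{Zin} remove contracted elliptic components in all dimensions, but not multiple covers of rational curves. We know of no earlier transformation of the form \eqref{eq:GV}, proved or conjectural, for any $n\geq6$.

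\subsection{Main results}
We construct such a transformation in all dimensions at once. The term \emph{universal number} is made precise in Definition \ref{def:universal}. Such a number is a polynomial in genus $0$ descendant invariants of $X$, whose insertions are components of $\ch(TX)$ and of the diagonal, and whose coefficients depend only on $n$, $\Lambda$, and $\beta$. The term \emph{ideal} is made precise in Definition \ref{def:ideal}.

\begin{thm}\label{thm:main}
For every $n\geq3$, there are universal numbers $e_\beta$ with the following properties.
\begin{enumerate}
\item For every Calabi--Yau $n$-fold, all $e_\beta$ are integers.
\item For every Calabi--Yau $n$-fold, all $n_{1,\beta}$ defined by \eqref{eq:GV} are integers.
\item If $X$ is ideal up to $\beta$, then $n_{1,\beta}$ is the number of smooth genus $1$ curves of class $\beta$ in $X$.
\end{enumerate}
\end{thm}

The following consequence involves no auxiliary definitions. Here $\mu$ is the M\"obius function.

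\begin{cor}\label{cor:main}
For every Calabi--Yau $n$-fold, the numbers
\[
b_\beta=24\sum_{d\gamma=\beta}\frac{\mu(d)}{d}N_{1,\gamma}
\]
are integers. Hence $\exp(24F_1)=\prod_\beta(1-q^\beta)^{-b_\beta}$ has integer coefficients. Moreover, $b_\beta\equiv e_\beta\pmod{24}$, so the residue of $b_\beta$ is determined by genus $0$ theory.
\end{cor}

\begin{rem}
We record what Theorem \ref{thm:main} does not assert.
\begin{enumerate}
\item We do not claim uniqueness. The residue of $e_\beta$ modulo $24$ is canonical, but our integer lift depends on the choice of a truncation order in Construction \ref{con:P}. For $n\leq5$, we do not compare our lift with the recursions of \cite{KP,PZ} on non-ideal manifolds.
\item For $n\geq6$, multiple covers can be limits of embedded rational curves even on a general $X$ \cite[Section 1.1]{PZ}. Parts (1) and (2) of the theorem hold there too. Such an $X$ is not ideal in our sense, and we do not prove that $n_{1,\beta}$ is then an actual count of curves.
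\end{enumerate}
\end{rem}

\subsection{Applications}
Both examples below concern the class $\ell$ of a line on a general hypersurface. They are computed in Section \ref{sec:lines}.

\begin{example}\label{ex:sharp}
The denominator of $N_{1,\ell}$ is divisible by $3$ for the quintic threefold and by $8$ for the septic fivefold. Thus no smaller positive integer can replace $24$ in Corollary \ref{cor:main}.
\end{example}

\begin{example}\label{ex:octic}
The lines on the octic sixfold form a smooth compact family, yet inserting the Chern number \eqref{eq:PZ} into \eqref{eq:GV} gives $n_{1,\ell}\notin\Z$. So the form \eqref{eq:GV} persists in all dimensions, but the formula \eqref{eq:PZ} does not.
\end{example}

\subsection{Methods}
Our starting point is the work of Blakey--Porcelli \cite{BP}. They show that the complex cobordism refinement of symplectic cohomology becomes, over $\C$, the ordinary theory with Chern character insertions. To do so, they forget the map to the target and keep only the universal curve with its vector bundle. The comparison can then be made universally by Grothendieck--Riemann--Roch, without following individual terms. We apply this idea to the $K$-theoretic refinement of Gromov--Witten theory and read the comparison backwards: the refined invariants are integers, so the ordinary ones satisfy congruences.

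For closed curves, comparisons of this kind go back to Coates--Givental \cite{CG} and Givental--Tonita \cite{GT}. In genus $0$, quantum $K$-theory was related to Gopakumar--Vafa invariants by Jockers--Mayr \cite{JM}, Chou--Lee \cite{CL}, and Chou \cite{Chou}.

Unlike the moduli spaces in \cite{BP}, ours have isotropy, so Riemann--Roch has a term for each automorphism $\tau$ of a stable map $C\to X$. If $C/\tau$ has genus $0$, the term is a universal number. If $C/\tau$ has genus $1$, we show that only translations contribute. A polynomial in the Hodge line bundle $\E$ separates the two cases, which gives our main technical result. Let $J_2(r)$ be the number of surjections $\Z^2\to\Z/r$, and set
\[
P(x)=\frac{(1-x^4)(1-x^6)}{(1-x)^2}\in\Z[x],\qquad P(1)=24.
\]

\begin{thm}\label{thm:tech}
For every Calabi--Yau $n$-fold and every $\beta$,
\[
\chi\big(\Mbar_1(X,\beta),\cO^\vir\otimes P(\E)\big)=24\sum_{r\gamma=\beta}\frac{J_2(r)}{r}N_{1,\gamma}.
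\]
\end{thm}

To obtain Theorem \ref{thm:main}, we subtract the covers of rational curves inside $K$-theory, where the subtraction cannot create denominators.

\section{Curves with bundles}

\subsection{Labelled curves}
Following Costello \cite{Cos}, a \emph{labelled curve} is a connected projective nodal curve with an element of $\Lambda$ attached to each irreducible component. In families, labels are additive under specialization. The sum of the labels is the \emph{class} of the curve. A component is \emph{active} if its label is non-zero and \emph{passive} otherwise. The curve is \emph{stable} if $2g_v-2+k_v>0$ for each passive component $v$, where $g_v$ is its geometric genus and $k_v$ is the number of branches of nodes on it.

Stable labelled curves of genus $g$ and class $\beta$ form a smooth Artin stack $\fM_{g,\beta}$ of finite type. It is \'etale over the stack of nodal curves, so smooth curves are dense in it. Any family of labelled curves of non-zero class has a stabilization, obtained by contracting unstable passive components.

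\subsection{Bundles}
For $g\in\{0,1\}$, let $\fB_{g,\beta}$ be the stack of pairs $(C,V)$, where $C\in\fM_{g,\beta}$ and $V$ is a rank $n$ vector bundle on $C$ with trivialized determinant. For $g=0$, we also impose the open condition that $V$ is trivial on each passive component. Bundles on curves are unobstructed, so $\fB_{g,\beta}\to\fM_{g,\beta}$ is smooth. We write $K(\fB_{g,\beta})$ for the Grothendieck group of perfect complexes, and $\pi$ for any universal curve.

A volume form on $X$ gives a morphism
\[
u:\Mbar_g(X,\beta)\to\fB_{g,\beta},\qquad(C,f)\mapsto(C,f^*TX).
\]
In $K$-theory, the virtual tangent complex of $\Mbar_g(X,\beta)$ is the pullback of
\[
\T=T\fM_{g,\beta}\oplus R\pi_*V.
\]

\subsection{Universal numbers}
Cohomology has complex coefficients. A class of degree $k$ on a smooth stack is \emph{pure} if it lies in the lowest weight part $W_kH^k$. Chern classes of perfect complexes are pure, and products and Gysin maps preserve purity.

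\begin{defin}\label{def:universal}
A \emph{universal number} is a function of $X$ given by a finite sum
\[
\sum_\gamma\int_{[\Mbar_0(X,\gamma)]^\vir}u^*\Omega_\gamma,
\]
where the $\Omega_\gamma\in H^*(\fB_{0,\gamma})$ are pure classes which depend on $X$ only through $n$ and $\Lambda$.
\end{defin}

Grothendieck--Riemann--Roch expresses $\ch(R\pi_*V)$ through fiber integrals of $\ch(V)$. We need the corresponding statement for every pure class. The proof follows the stratification arguments of Oprea \cite{Opr} and Bae--Schmitt \cite{BS}.

For a labelled dual tree $\Gamma$, let $\fB_\Gamma\to\fB_{0,\gamma}$ be the finite gluing map. Its source parameterizes bundles on curves glued from pointed labelled curves $C_v$, one for each vertex $v$. On $\fB_\Gamma$ we have the $\psi$-classes of the half-edges and the classes
\[
\kappa_v(a,b)=\pi_{v*}\big(c_1(\omega_{\pi_v})^a\,\ch_b(V)\big).
\]

\begin{lem}\label{lem:taut}
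The pure cohomology of $\fB_{0,\gamma}$ is spanned by the pushforwards from the $\fB_\Gamma$ of monomials in these classes.
\end{lem}

\begin{proof}
Stratify $\fB_{0,\gamma}$ by dual tree. The open substack $\fB_\Gamma^\circ$ on which all $C_v$ are smooth is finite \'etale over the corresponding stratum. Gysin sequences are right exact on pure parts. It therefore suffices to show that the given classes generate the pure cohomology of $\fB_\Gamma^\circ$. For the same reason, we may drop the open condition on $V$.

Now $\fB^\circ_\Gamma$ fibers over a product of stacks of smooth rational curves with $k$ marked points. For $k\geq3$ such a factor is open in an affine space, so it has no pure classes of positive degree. For $k=1,2$ its cohomology is generated by a $\psi$-class. For $k=0$ it is $B\mathrm{PGL}_2$, whose cohomology is generated by $\kappa_v(3,0)$.

The fiber is an iterated fiber product of copies of $\mathrm{Bun}_{\mathrm{SL}_n}(\PP^1)$ over $B\mathrm{SL}_n$. By \cite{AB}, the cohomology of $\mathrm{Bun}_{\mathrm{SL}_n}(\PP^1)$ is polynomial on the K\"unneth components of $\ch_2(V),\ldots,\ch_n(V)$. In particular it is free over $H^*(B\mathrm{SL}_n)$, so these components generate the cohomology of the fiber. They are the restrictions of $\kappa_v(0,b)$ and $-\frac12\kappa_v(1,b)$. The Leray--Hirsch theorem finishes the proof.
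\end{proof}

Each factor $\kappa_v(a,b)$ can be traded for an additional marked point with a descendant of $\ch_b(TX)$. By the splitting axiom, a universal number is therefore a polynomial in genus $0$ descendant invariants, as stated in the introduction.

\section{Kawasaki--Riemann--Roch}

\subsection{The virtual formula}
Let $M=\Mbar_g(X,\beta)$, with virtual structure sheaf $\cO^\vir$ as in \cite{Lee}. The inertia stack $IM$ parameterizes stable maps together with an automorphism $\tau$. The pullback to $IM$ of a perfect complex $\xi$ splits into eigencomplexes $\xi_\zeta$ of $\tau$. Set
\[
\widetilde{\ch}(\xi)=\sum_\zeta\zeta\,\ch(\xi_\zeta),\qquad
\widetilde{\Td}(\xi)=\Td(\xi_1)\prod_{\zeta\neq1}\Td_\zeta(\xi_\zeta),
\]
where $\Td_\zeta$ is the multiplicative class of the series $(1-\zeta^{-1}e^{-x})^{-1}$. The map $\widetilde{\ch}$ is a ring homomorphism. The invariant part of the obstruction theory of $M$ is a perfect obstruction theory on $IM$. We use the following form of Kawasaki's theorem.

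\begin{thm}[Tonita \cite{Ton}]
For every perfect complex $\xi$ on $M$,
\begin{equation}\label{eq:KRR}
\chi(M,\cO^\vir\otimes\xi)=\int_{[IM]^\vir}\widetilde{\ch}(\xi)\,\widetilde{\Td}(u^*\T).
\end{equation}
\end{thm}

The left hand side is an integer, being the Euler characteristic of a bounded coherent complex on a proper Deligne--Mumford stack over $\C$.

\subsection{The inertia stack}
We show that $IM$ is pulled back from a stack which does not involve $X$. Recall that the quotient of a family of nodal curves by a finite group is again such a family, and that its formation commutes with base change.

\begin{construction}
Fix $g\in\{0,1\}$ and $\beta$. For $r\geq1$, $h\leq g$, and $\gamma\leq\beta$, let $\fK=\fK(r,h,\gamma)$ be the stack of the following data:
\begin{enumerate}
\item a connected nodal curve $C$ of genus $g$, with an automorphism $\tau$ of exact order $r$ such that $C/\tau$ has genus $h$;
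\item a labelling of $C/\tau$ of class $\gamma$.
\end{enumerate}
We label each component of $C$ by the label of its image, multiplied by its degree over that image, and we require that this makes $C$ stable of class $\beta$. Let $C'$ be the stabilization of $C/\tau$, and let $\varphi:C\to C'$ be the induced map. Sending the data to $C'$ defines
\[
\rho:\fK\to\fM_{h,\gamma}.
\]
\end{construction}

Only finitely many of these stacks are non-empty. Indeed, stability bounds the number of components and nodes of $C$, so a bounded power of $\tau$ preserves every component and every branch. The order of this power is bounded on passive components by stability, and on active components by the degree of $\beta$.

\begin{lem}\label{lem:proper}
The stack $\fK$ is smooth, and $\rho$ is proper and of Deligne--Mumford type.
\end{lem}

\begin{proof}
The obstructions to deforming $(C,\tau)$ lie in $\mathrm{Ext}^2(\Omega_C,\cO_C)^\tau=0$, and a labelling is \'etale data. So $\fK$ is smooth.

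Let $C'\to B$ be a family in $\fM_{h,\gamma}$, which we may assume projective by working \'etale locally. Write $\Mbar_g(C'/B)$ for the stack of stable maps to its fibers of degree at most $r$ over each component. It is a proper Deligne--Mumford stack over $B$. So is the open and closed part $I$ of its inertia on which the automorphism has order $r$ and the quotient curve has genus $h$. Taking the quotient and stabilizing gives $I\to\Mbar_h(C'/B)$. The identity of $C'$ gives a section $B\to\Mbar_h(C'/B)$. Their fiber product is proper and Deligne--Mumford over $B$.

We claim that $\fK\times_{\fM_{h,\gamma}}B$ is the open and closed part of this fiber product where the induced class is $\beta$. Only the two stability conditions need comparing. A component contracted by $\varphi$ is passive, and there the conditions agree. A passive component $v$ which is not contracted covers a passive component $w$ of $C'$. Since preimages of nodes of $C/\tau$ are nodes, we have $k_v\geq k_w$ and $g_v\geq g_w$. Hence $v$ is automatically stable.
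\end{proof}

As $\rho$ is a Deligne--Mumford type morphism of smooth stacks, it has a refined pullback $\rho^!$, cf.\ \cite{Man}.

\begin{lem}\label{lem:inertia}
We have
\[
I\Mbar_g(X,\beta)=\coprod_{r,h,\gamma}\fK(r,h,\gamma)\times_{\fM_{h,\gamma}}\Mbar_h(X,\gamma),
\]
and the virtual class of each piece is $\rho^![\Mbar_h(X,\gamma)]^\vir$.
\end{lem}

\begin{proof}
A $\tau$-invariant stable map $f$ descends to $C/\tau$ and labels it. Hence $f=f'\circ\varphi$ for a unique stable map $f':C'\to X$. Conversely, $f'\circ\varphi$ is stable exactly when the labelled curve $C$ is. This proves the first claim.

The map $C/\tau\to C'$ contracts only trees of rational curves, so $(R\varphi_*\cO_C)^\tau=\cO_{C'}$. The invariant part of the virtual tangent complex therefore has class
\[
T\fK+R\pi_*f'^*TX.
\]
By functoriality of virtual pullbacks \cite{Man}, $\rho^![\Mbar_h(X,\gamma)]^\vir$ is the virtual class of a perfect obstruction theory on the same stack with the same class in $K$-theory. By Siebert's formula \cite{Sie}, a virtual class depends only on the stack and this $K$-theory class.
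\end{proof}

\subsection{The two kinds of sectors}
Call a piece in Lemma \ref{lem:inertia} \emph{rational} if $h=0$ and \emph{elliptic} if $h=1$.

\begin{prop}\label{prop:sectors}
\leavevmode
\begin{enumerate}
\item For $g\in\{0,1\}$ and $\xi\in K(\fB_{g,\beta})$, the contribution of the rational sectors to $\chi(\Mbar_g(X,\beta),\cO^\vir\otimes u^*\xi)$ is a universal number.
\item For $Q\in\Z[x]$, the contribution of the elliptic sectors to $\chi(\Mbar_1(X,\beta),\cO^\vir\otimes Q(\E))$ is
\[
Q(1)\sum_{r\gamma=\beta}\frac{J_2(r)}{r}N_{1,\gamma}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
The smooth stack $\widetilde\fK=\fK\times_{\fM_{h,\gamma}}\fB_{h,\gamma}$ carries the family $(C,\varphi^*V)$ of objects of $\fB_{g,\beta}$, together with the automorphism $\tau$. Thus the integrand of \eqref{eq:KRR} is pulled back from the pure class
\[
\Theta=\widetilde{\ch}(\xi)\,\widetilde{\Td}(\T)\in H^*(\widetilde\fK),
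\]
which does not involve $X$. We also write $\rho$ for the projection $\widetilde\fK\to\fB_{h,\gamma}$. By Lemmas \ref{lem:proper} and \ref{lem:inertia} and the projection formula, a rational sector contributes
\[
\int_{\rho^![\Mbar_0(X,\gamma)]^\vir}\Theta=\int_{[\Mbar_0(X,\gamma)]^\vir}u^*\rho_*\Theta.
\]
This proves (1).

Now let $h=1$ and $\xi=Q(\E)$. The class $[\Mbar_1(X,\gamma)]^\vir$ is a $0$-cycle. It therefore suffices to compute, for each point $b$ of $\fB_{1,\gamma}$, the number
\[
w(b)=\int_{\rho^![b]}\Theta.
\]
Since $\rho$ is proper, $w$ is locally constant by conservation of number. Smooth curves are dense, so we may assume that $b=(C',V)$ with $C'$ smooth.

Consider a point of the fiber over $b$. Some component of $C$ dominates $C'$, so it is smooth of genus $1$ and \'etale over $C'$. All other components are rational and passive, and they form trees. A leaf of such a tree would be unstable, so there are none. Hence $\varphi$ is a connected \'etale $\Z/r$-cover, $\tau$ is a translation, and $\beta=r\gamma$. In particular, $w=0$ if $\beta\neq r\gamma$.

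If $\beta=r\gamma$, then $\rho$ is \'etale over $b$, and the fiber consists of $J_2(r)$ points with automorphism group $\Z/r$. A translation acts trivially on $\E$ and on $H^*(C,T_C)$. Each eigencomplex of $R\Gamma(C,\varphi^*V)$ is $R\Gamma(C',V\otimes L)$ for a torsion line bundle $L$, and has rank $0$ by Riemann--Roch. So $\T_\zeta$ has rank $0$ for every $\zeta\neq1$, and $\Theta$ restricts to $Q(1)$. We conclude that $w=Q(1)J_2(r)/r$, which proves (2).
\end{proof}

\subsection{The Hodge bundle}

\begin{lem}\label{lem:hodge}
The relation $(1-\E^4)(1-\E^6)=0$ holds in the $K$-theory of $\fM_{1,\beta}$.
\end{lem}

\begin{proof}
On a smooth atlas, choose a section through the smooth locus of the curve, forget the labels, and stabilize. This gives a map to $\Mbar_{1,1}$ which preserves the Hodge bundle. The Eisenstein series of weights $4$ and $6$ pull back to sections of $\E^4$ and $\E^6$ with no common zero. On the dense open locus of smooth curves they do not depend on the chosen section, so they descend to $\fM_{1,\beta}$. Their Koszul complex is exact, which gives the relation.
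\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
On a connected component of a rational sector, let $\zeta$ be the eigenvalue of $\tau$ on $\E$. We have $H^1(C,\cO_C)^\tau=H^1(C/\tau,\cO)=0$, so $\zeta\neq1$. Hence $\widetilde{\ch}(1-\E)=1-\zeta e^{c_1(\E)}$ is invertible. Lemma \ref{lem:hodge} says that $(1-\E)^2P(\E)=0$, so $\widetilde{\ch}(P(\E))$ vanishes on every rational sector. Now apply \eqref{eq:KRR} and Proposition \ref{prop:sectors}(2) with $Q=P$.
\end{proof}

\section{Multiple covers}

\subsection{Stacks of covers}
For $C'\in\fM_{0,\gamma}$, let $\overline{C'}$ be the curve obtained by collapsing each connected union of passive components to a point. This works in families. Locally on the base, choose a line bundle $L$ of degree $0$ on passive components and of positive degree on active ones. Since $H^1(C',L^k)=0$, the family $\mathrm{Proj}\bigoplus_k\pi_*L^k$ is flat and commutes with base change, and it does not depend on $L$. A bundle which is trivial on the passive components descends to $\overline{C'}$. So does any stable map with the given labelling.

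For $g\in\{0,1\}$ and $\gamma\leq\beta$, let
\[
\Cov^g_{\beta,\gamma}\to\fM_{0,\gamma}
\]
be the stack of genus $g$ stable maps $\varphi:C\to\overline{C'}$ which have degree $d_v\geq1$ over each component $v$ and satisfy $\sum_vd_v\gamma_v=\beta$. Here $\gamma_v$ is the label of $v$. These conditions are open and closed, so the morphism is proper and of Deligne--Mumford type. We obtain a correspondence
\[
\fB_{0,\gamma}\xleftarrow{\;p\;}\Cov^g_{\beta,\gamma}\times_{\fM_{0,\gamma}}\fB_{0,\gamma}\xrightarrow{\;s\;}\fB_{g,\beta},\qquad s(\varphi,V)=(C,\varphi^*V).
\]

Let $\cM_\gamma\subset\Mbar_0(X,\gamma)$ be the open locus where $\overline{C'}\to X$ is a closed embedding. Its points have no automorphisms. Set
\[
Z^g_{\beta,\gamma}=\Cov^g_{\beta,\gamma}\times_{\fM_{0,\gamma}}\cM_\gamma.
\]
Composition of maps gives a morphism $Z^g_{\beta,\gamma}\to\Mbar_g(X,\beta)$.

\begin{defin}\label{def:ideal}
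We say $X$ is \emph{ideal up to $\beta$} if the following hold for every $\delta\leq\beta$.
\begin{enumerate}
\item $\cM_\delta$ is proper, and $H^1(C',f^*TX)=0$ at each of its points.
\item The map $\cM_\delta\amalg\coprod_{\gamma<\delta}Z^0_{\delta,\gamma}\to\Mbar_0(X,\delta)$ is an isomorphism.
\item The map $\coprod_{\gamma\leq\delta}Z^1_{\delta,\gamma}\to\Mbar_1(X,\delta)$ is an open and closed immersion. Its complement consists of \'etale covers $f:C\to E$ of smooth genus $1$ curves $E\subset X$ with $H^0(C,f^*N_E)=0$.
\end{enumerate}
\end{defin}

In words, embedded rational curves form smooth compact families, their covers deform only as covers, and all other curves of genus at most $1$ are super-rigid elliptic curves. This is modelled on the hypotheses from which \cite{KP,PZ} derive their formulas.

\subsection{Virtual structure sheaves from normal cones}
The obstruction theory of $Z^g_{\beta,\gamma}$ comes from $X$. To describe its virtual structure sheaf without reference to $X$, we use Thomas's $K$-theoretic Fulton class \cite{Tho}.

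Let $Z\to B$ be of finite type and of Deligne--Mumford type, with intrinsic normal cone $\mathfrak{c}_{Z/B}\to Z$. Let $A_k$ be the weight $k$ part, for the scaling action, of the derived pushforward of its structure sheaf. If $Z$ is cut out by an ideal $I$ in a space $Y$ smooth over $B$, then $A_k$ is the bounded coherent complex
\[
I^k/I^{k+1}\to I^{k-1}/I^k\otimes\Omega^1_{Y/B}\to I^{k-2}/I^{k-1}\otimes\Omega^2_{Y/B}\to\cdots.
\]
The series $A_t(Z/B)=\sum_k[A_k]t^k$ commutes with flat base change. For a perfect complex $F$, write $\Sym_t(F)=\sum_k[\Sym^kF]t^k$, and extend this multiplicatively to differences.

\begin{lem}\label{lem:fulton}
There is an integer $D$, depending only on $n$ and $\Cov^g_{\beta,\gamma}\to\fM_{0,\gamma}$, with the following property. Let $B\to\fM_{0,\gamma}$ be a smooth morphism from an algebraic space of dimension $n-3$, and let $Z=\Cov^g_{\beta,\gamma}\times_{\fM_{0,\gamma}}B$. Suppose $Z$ has a perfect obstruction theory with a global resolution, whose virtual tangent complex $T$ has non-negative rank. Then
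\begin{equation}\label{eq:fulton}
A_t(Z/B)\cdot\Sym_t(T^\vee-\Omega_B)
\end{equation}
is a polynomial in $t$ of degree at most $D$, and its value at $t=1$ is $\cO^\vir$.
\end{lem}

\begin{proof}
The obstruction theory embeds the absolute cone $\mathfrak{c}_Z$ in the vector bundle stack $h^1/h^0(T)$. The class $\cO^\vir$ is the derived restriction of $\cO_{\mathfrak{c}_Z}$ to the zero section. Let $\cO^\vir_t$ record this restriction with its weights. The graded class of the algebra of functions on $h^1/h^0(T)$ is $\Sym_t(T^\vee)^{-1}$. The Koszul resolution of the zero section therefore gives
\[
\cO^\vir_t=A_t(Z/\C)\cdot\Sym_t(T^\vee).
\]
Since $\mathfrak{c}_Z$ is the quotient of $\mathfrak{c}_{Z/B}$ by $TB$, we have $A_t(Z/\C)=A_t(Z/B)\cdot\Sym_t(-\Omega_B)$. Thus \eqref{eq:fulton} equals $\cO^\vir_t$.

It remains to bound the weights, which is a local question. Cover $\Cov^g_{\beta,\gamma}\to\fM_{0,\gamma}$ by finitely many charts $Z_0\subset Y_0\to B_0$, with $Y_0$ smooth over $B_0$ of relative dimension at most $m$. On each chart choose generators $x$ of $I/I^2$. The Koszul homology $H(x)$ of $x$ acting on $\bigoplus_kI^k/I^{k+1}$ is coherent on $Z_0$. So it lies in weights at most some $D_0$, and this bound survives flat base change.

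Locally on $Z$, the obstruction theory is given by another system $y$ of generators of $I/I^2$. Their number is $e=\dim Y-\operatorname{rk}T\leq m+n-3$, where $Y$ is the base change of $Y_0$, and the homology of the derived restriction is $H(y)$. Each of the two systems lies in the span of the other. Hence $H(y)$ is a direct summand of
\[
H(x,y)\cong H(x)\otimes\textstyle\bigwedge^\bullet\C^e,
\]
where $\C^e$ has weight $1$. So $D=D_0+m+n-3$ suffices.
\end{proof}

\subsection{Subtracting the rational curves}

\begin{construction}\label{con:P}
For each $g,\beta,\gamma$, fix $D$ as in Lemma \ref{lem:fulton}. Let $G$ be the sum of the coefficients of $t^0,\ldots,t^D$ in the series
\[
A_t\big(\Cov^g_{\beta,\gamma}/\fM_{0,\gamma}\big)\cdot\Sym_t\big(s^*\T^\vee-p^*\T^\vee\big)
\]
on $\Cov^g_{\beta,\gamma}\times_{\fM_{0,\gamma}}\fB_{0,\gamma}$. Since $p$ is proper and $\fB_{0,\gamma}$ is smooth, we may define
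\[
\Phi^g_{\beta,\gamma}:K(\fB_{g,\beta})\to K(\fB_{0,\gamma}),\qquad\xi\mapsto Rp_*(G\otimes s^*\xi).
\]
By descending induction on $\gamma\leq\beta$, define
\begin{equation}\label{eq:xi}
\xi_{\beta,\gamma}=\Phi^1_{\beta,\gamma}(1)-\sum_{\gamma<\delta\leq\beta}\Phi^0_{\delta,\gamma}(\xi_{\beta,\delta})\in K(\fB_{0,\gamma}).
\end{equation}
These classes do not involve $X$. Finally, set
\[
S_\beta=\sum_{\gamma\leq\beta}\chi\big(\Mbar_0(X,\gamma),\cO^\vir\otimes u^*\xi_{\beta,\gamma}\big),\qquad
\chi_\beta=\chi\big(\Mbar_1(X,\beta),\cO^\vir\big).
\]
\end{construction}

\begin{prop}\label{prop:S}
The number $S_\beta$ is a universal number and is always an integer. If $X$ is ideal up to $\beta$, then
\[
\chi_\beta-S_\beta=\sum_{d\gamma=\beta}\sigma(d)\,\epsilon_\gamma,
\]
where $\epsilon_\gamma$ is the number of smooth genus $1$ curves of class $\gamma$ in $X$.
\end{prop}

\begin{proof}
It is an integer by definition. In genus $0$ every sector is rational, so it is universal by Proposition \ref{prop:sectors}(1).

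Suppose $X$ is ideal up to $\beta$. By condition (1) of Definition \ref{def:ideal}, each $\cM_\gamma$ with $\gamma\leq\beta$ has dimension $n-3$, is smooth over $\fM_{0,\gamma}$, and has tangent class $u^*\T$. Each $Z^g_{\delta,\gamma}$ occurring in conditions (2) and (3) inherits an obstruction theory from $\Mbar_g(X,\delta)$, whose tangent class is the pullback of $s^*\T$. By Lemma \ref{lem:fulton}, its virtual structure sheaf is the pullback of $G$. Both $\cM_\gamma$ and $\fB_{0,\gamma}$ are flat over $\fM_{0,\gamma}$, so $Rp_*$ commutes with base change along $u:\cM_\gamma\to\fB_{0,\gamma}$. Therefore
\begin{equation}\label{eq:cover}
\chi\big(Z^g_{\delta,\gamma},\cO^\vir\otimes u^*\xi\big)=\chi\big(\cM_\gamma,u^*\Phi^g_{\delta,\gamma}(\xi)\big)\qquad\text{for all }\xi\in K(\fB_{g,\delta}).
\end{equation}
Condition (2), together with \eqref{eq:cover} and \eqref{eq:xi}, now gives
\begin{align*}
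S_\beta&=\sum_{\gamma\leq\beta}\chi\Big(\cM_\gamma,\;u^*\xi_{\beta,\gamma}+\sum_{\gamma<\delta\leq\beta}u^*\Phi^0_{\delta,\gamma}(\xi_{\beta,\delta})\Big)\\
&=\sum_{\gamma\leq\beta}\chi\big(\cM_\gamma,u^*\Phi^1_{\beta,\gamma}(1)\big)=\sum_{\gamma\leq\beta}\chi\big(Z^1_{\beta,\gamma},\cO^\vir\big).
\end{align*}
So $\chi_\beta-S_\beta$ is the contribution of the complement in condition (3). At a point $f$ of that complement, the virtual tangent complex is $R\Gamma(C,f^*N_E)$. It has rank $0$ and no $H^0$, so it vanishes. Hence $f$ is an isolated reduced point with $\cO^\vir=\cO$, and it contributes $\chi(B\mathrm{Aut}(f),\cO)=1$. Finally, a smooth genus $1$ curve has $\sigma(d)$ connected \'etale covers of degree $d$.
\end{proof}

For an arithmetic function $a$ and a family of numbers $(F_\beta)$, write
\[
(a*F)_\beta=\sum_{d\gamma=\beta}a(d)F_\gamma.
\]
This is an action of the ring of arithmetic functions under Dirichlet convolution. An integer-valued $a$ with $a(1)=1$ has an integer-valued inverse $a^{-1}$. Let $\mathbf{1}(d)=1$ and $\iota(d)=d$. From $J_2*\mathbf{1}=\iota^2$ and $\sigma=\mathbf{1}*\iota$, we get
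\begin{equation}\label{eq:dirichlet}
\frac{J_2}{\iota}*\frac{\sigma}{\iota}=\frac{\iota^2*\iota}{\iota}=\sigma,\qquad\frac{\sigma}{\iota}=\frac1\iota*\mathbf{1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Define rational numbers $\nu_\beta$ by $N_1=(\sigma/\iota)*\nu$. By Theorem \ref{thm:tech} and \eqref{eq:dirichlet}, each $24(\sigma*\nu)_\beta$ is an Euler characteristic. Hence
\begin{equation}\label{eq:24}
24\,\nu_\beta\in\Z.
\end{equation}
Proposition \ref{prop:sectors} with $\xi=1$ and $Q=1$ gives
\[
\chi_\beta=(\sigma*\nu)_\beta+R_\beta,
\]
where $R_\beta$, the contribution of the rational sectors, is a universal number. We define
\[
e=24\cdot\mathbf{1}*\sigma^{-1}*(S-R),\qquad n_1=\sigma^{-1}*(\chi-S).
\]
By Proposition \ref{prop:S}, each $e_\beta$ is a universal number and each $n_{1,\beta}$ is an integer.

Since $\sigma*(\nu-n_1)=S-R$, we have $e=24\cdot\mathbf{1}*(\nu-n_1)$. By \eqref{eq:24}, each $e_\beta$ is therefore an integer. Moreover, \eqref{eq:dirichlet} gives
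\[
N_1=\frac\sigma\iota*n_1+\frac1{24}\cdot\frac1\iota*e,
\]
which is \eqref{eq:GV}. This proves (1) and (2).

If $X$ is ideal up to $\beta$, it is ideal up to every $\gamma\leq\beta$. Proposition \ref{prop:S} then gives $(\sigma*n_1)_\gamma=(\sigma*\epsilon)_\gamma$ for all $\gamma\leq\beta$, so $n_{1,\beta}=\epsilon_\beta$. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The inverse of $1/\iota$ is $\mu/\iota$, so $b=24\cdot\mathbf{1}*\nu=e+24\cdot\mathbf{1}*n_1$. The product formula restates the identity $24N_1=(1/\iota)*b$.
\end{proof}

\section{Lines on hypersurfaces}\label{sec:lines}

\subsection{The degree one invariant}
Let $X\subset\PP^{n+1}$ be a general hypersurface of degree $n+2$. Its lines form a smooth $(n-3)$-fold $\cM\subset\mathrm{Gr}(2,n+2)$, the zero locus of a section of $\Sym^{n+2}U^\vee$, where $U$ is the tautological subbundle. Let $\pi:\mathcal{C}\to\cM$ be the universal line, and let $N$ be the rank $n-1$ bundle on $\mathcal{C}$ formed by the normal bundles of the lines.

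We have $\Mbar_1(X,\ell)=\Mbar_{1,1}\times\mathcal{C}$, with obstruction bundle $\E^\vee\boxtimes N$. Since $\int_{\Mbar_{1,1}}c_1(\E)=1/24$, we get
\[
24N_{1,\ell}=-\int_{\mathcal{C}}c_{n-2}(N).
\]
As $R\pi_*N=T\cM$, the projective bundle formula gives $N=\pi^*T\cM+W$ in $K$-theory, where $W=\pi^*F\otimes\cO(-1)$ for a class $F$ of rank $2$. We push forward the Chern classes of $W$ in turn.
\begin{itemize}
\item We have $c_1(W)=c_1(\omega_\pi)-\pi^*c_1(\cM)$, so $\pi_*c_1(W)=-2$.
\item The class $c_2(W)-c_1(W)^2/4$ is a pullback and $\pi_*(c_1(\omega_\pi)^2)=0$, so $\pi_*c_2(W)=c_1(\cM)$.
\item We have $c_3(W)=\pi^*c_3(F)$, so $\pi_*c_3(W)=0$.
\item We have $c_4(W)=\pi^*c_4(F)+\pi^*c_3(F)\,c_1(\cO(1))$, so $\pi_*c_4(W)=c_3(F)$.
\end{itemize}
Thus, for $n\leq6$,
\begin{equation}\label{eq:lines}
24N_{1,\ell}=\int_\cM\big(2c_{n-3}-c_1c_{n-4}\big)-\int_\cM c_3(F),
\end{equation}
and the last term is present only for $n=6$. Below, $a$ and $b$ are the Chern roots of $U^\vee$.

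\subsection{Computation of Example \ref{ex:sharp}}
For the quintic, \eqref{eq:lines} gives $N_{1,\ell}=2875/12$.

For the septic, $c_1(\cM)=-21(a+b)$ and $c_8(\Sym^7U^\vee)\equiv(ab)^4\pmod2$. The class $ab$ is the condition that a line lies in a hyperplane. Hence
\[
24N_{1,\ell}\equiv\int_\cM c_1^2\equiv\int_{\mathrm{Gr}(2,3)}(a+b)^2=1\pmod2,
\]
so the denominator of $N_{1,\ell}$ is divisible by $8$.

\subsection{Computation of Example \ref{ex:octic}}
By \eqref{eq:lines}, using \eqref{eq:PZ} on the octic would give $n_{1,\ell}=-\frac1{24}\int_\cM c_3(F)$. Twisting a class of rank $2$ by a line bundle does not change $c_3$. Up to such a twist,
\[
F=-R\pi_*\big(N\otimes\cO(-1)\big)=\Sym^7U^\vee-\cO^8/U.
\]
Modulo $3$, we have $c_9(\Sym^8U^\vee)\equiv(ab)^3(a+b)^3$ and
\[
c\big(\Sym^7U^\vee-\cO^8/U\big)\equiv(1+a)^3(1+b)^3(1-a-b)^2(1-a)(1-b).
\]
The degree $3$ part of the last expression is congruent to $ab(a+b)$. Therefore
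\[
\int_\cM c_3(F)\equiv\int_{\mathrm{Gr}(2,8)}(ab)^4(a+b)^4=\int_{\mathrm{Gr}(2,4)}(a+b)^4=2\pmod3,
\]
and this value of $n_{1,\ell}$ is not an integer.

\begin{rem}
By the Porteous formula, $\int_\cM c_3(F)$ counts the lines whose normal bundle has a summand of positive degree. Pandharipande--Zinger find $133430226944$ such lines \cite[Section 1.1]{PZ}, which is indeed $2$ modulo $3$.
\end{rem}

\end{document}
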